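\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\def\o{\omega}
\def\ddb{i\partial\bar\partial}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}

\title{Compactness of K\"ahler potentials along the Calabi flow without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unconditional $L^q$ estimate, $q>1$, for the volume form along the Calabi flow, in every dimension and every K\"ahler class. It follows that the potentials stay H\"older continuous up to a finite time singularity and, for the weak flow, beyond it. The estimate is uniform in time whenever the $\cI$ functional is bounded.
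\end{abstract}

\section{Introduction}

This paper is about a priori estimates for the Calabi flow that need no hypothesis on the curvature. Throughout, $(X,\o)$ is a compact K\"ahler manifold of dimension $n\ge2$, scaled so that $\int_X\o^n=1$, and
\[
\cH:=\{\phi\in C^\infty(X):\ \o_\phi:=\o+\ddb\phi>0\}.
\]
For $\phi\in\cH$ we write $f_\phi:=\o_\phi^n/\o^n$ for the volume ratio, $S_\phi$ for the scalar curvature, $\bar S$ for its average, and $\cI(\phi):=\int_X\phi(\o^n-\o_\phi^n)$. The Calabi flow is the equation
\[
\partial_t\phi_t=S_{\phi_t}-\bar S .
\]
It is the gradient flow of the K-energy $\cK$ for the $L^2$ Mabuchi metric, and it stops at constant scalar curvature K\"ahler (cscK) metrics.

Since Yau \cite{Y} and Ko\l odziej \cite{Ko}, compactness of K\"ahler potentials has been obtained by controlling the volume ratio. The Calabi flow has order four, so the maximum principle gives no such control, and it has been customary to assume a curvature bound. Chen and He \cite{CH} did this with the Ricci curvature and the $C^0$ norm of the potential. The second assumption was later weakened:

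\begin{theorem}[Chen--Darvas--He \cite{CDH}]
Potentials $\phi\in\cH$ with $\sup_X\phi=0$, $\cI(\phi)\le C$ and $\Ric\o_\phi\le C\o_\phi$ are uniformly bounded, and so are their Laplacians. If in addition $\Ric\o_\phi\ge-C\o_\phi$, they are bounded in $C^{3,\alpha}$.
\end{theorem}

Chen and Cheng \cite{CC} replaced the Ricci curvature by the scalar curvature. The flow is now known to extend under an $L^q$ bound on $S$ with $q>n$ \cite{LZZ}, under certain space-time integral bounds \cite{LZ}, and on surfaces under a bound on the Sobolev constant \cite{LWZ}. Some hypothesis is necessary, because the flow can develop a finite time singularity on $\mathbb{CP}^{10}$ \cite{OA}.

The object that always exists is the \emph{weak Calabi flow} of Streets \cite{St} and Berman--Darvas--Lu \cite{BDL1}. It is a curve in the completion $(\cE^2,d_2)$ of $\cH$, defined for all $t\geq 0$, and it agrees with the smooth flow while the latter exists. Along it one controls the distance $d_2$, the entropy and the Calabi energy. For $n\ge2$, finite entropy does not force a potential to be bounded \cite{DGL}. To our knowledge no unconditional $C^0$ estimate was available, even up to the first singular time. Our main result provides one.

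\begin{theorem}\label{main}
Let $0<p<\frac1{n+1}$. Let $\phi_0$ be a bounded $\o$-psh function with $\o_{\phi_0}^n=f_0\,\o^n$ and $f_0\in L^{1+p}$; for instance, let $\phi_0\in\cH$. Let $(\phi_t)_{t\ge0}$ be the weak Calabi flow starting from $\phi_0$. Then for every $t\geq 0$ we have $\o_{\phi_t}^n=f_t\,\o^n$ with $f_t\in L^{1+p}$, and
\begin{equation}\label{mainest}
\log\|f_t\|_{L^{1+p}}+\osc_X\phi_t\le C\Big(1+\log\|f_0\|_{L^{1+p}}+\min\Big\{t,\ \sup_{s\le t}\cI(\phi_s)\Big\}\Big),
\end{equation}
where $C=C(X,\o,p)$. Moreover, $t\mapsto\phi_t$ is a continuous curve in $C^\alpha(X)$ for every $0<\alpha<\frac{2p}{n+(n+1)p}$.
\end{theorem}

Norms are taken with respect to $\o$. For smooth initial data every $\alpha<2/(n+1)^2$ is allowed. Linear growth in $t$ cannot be avoided, as it occurs for the flow starting from an extremal metric that is not cscK. The theorem restricts what can happen at a singularity:

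\begin{corollary}\label{sing}
Let $(\phi_t)_{t\in[0,T)}$ be a smooth Calabi flow with $T<\infty$.
\begin{itemize}
\item[(i)] As $t\to T$, the potentials converge in $C^\alpha$ for every $\alpha<2/(n+1)^2$. The volume ratios stay bounded in $L^q$ for every $q<\frac{n+2}{n+1}$.
\item[(ii)] The diameters of $\o_{\phi_t}$ are bounded. For each $\delta\in(0,1)$, balls of radius $r\le1$ have volume at least $c_\delta r^{2n+\delta}$. For each $q\in(1,\frac n{n-1})$, the Sobolev inequality $W^{1,2}\subset L^{2q}$ holds with a uniform constant. In particular the family $(X,\o_{\phi_t})$ is Gromov--Hausdorff precompact.
\end{itemize}
\end{corollary}

When a cscK metric exists, the weak flow converges in the $L^1$ Mabuchi metric \cite{BDL1}. It is pointed out in \cite{CDH} that convergence in H\"older norms was open. It follows from the second bound in \eqref{mainest}:

\begin{corollary}\label{conv}
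If $[\o]$ contains a cscK metric, then every flow as in Theorem \ref{main} converges in $C^\alpha$, as $t\to\infty$, to a smooth cscK potential.
\end{corollary}

The proof rests on a new Lyapunov functional. For a large constant $A$ we consider
\[
\cN(\phi):=\frac1p\log\int_Xf_\phi^{1+p}e^{-pA\phi}\,\o^n+A\,E(\phi),
\]
where $E$ is the Monge--Amp\`ere energy. We show that $\frac{d}{dt}\cN\le C$ along the flow, and that $\cN$ decreases as soon as it exceeds a fixed multiple of $1+\cI$. The first fact comes from an integral identity whose leading term is $|R|^2-\frac p{1-p}(\tr R)^2$, with $R=\Ric\o_\phi+A\o_\phi$. This term is positive definite exactly when $p<\frac1{n+1}$. The second fact, and the passage to the weak flow, use the convexity of $\cN$ along geodesics.

Several ideas come from elsewhere. Finding entropies for fourth order equations by integration by parts is familiar for thin film equations \cite{JM}, and carrying them to minimizing movements by convexity is in the spirit of \cite{MMS}. A square similar to $|B|^2$ below appears in the gradient estimate of \cite{CC}. We use auxiliary Monge--Amp\`ere equations as in \cite{CC,GPT}. Smooth approximate solutions of the proximal equation of the K-energy were constructed by Hisamoto \cite{Hi} and K.~Zhang \cite{Zh}; we prove the version that we need.

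Finally, we note what the method does not give. We obtain neither a lower bound for the volume ratio nor a second order estimate. The Sobolev exponent in Corollary \ref{sing} stays below the Euclidean one, so the corollary does not supply the hypothesis of \cite{LWZ}.

\section{The compactness theorem}

We fix $p\in(0,\frac1{n+1})$. Unless stated otherwise, constants depend only on $(X,\o,p)$. We write $F_\phi=\log f_\phi$ and
\[
E(\phi)=\frac1{n+1}\sum_{j=0}^n\int_X\phi\,\o^j\wedge\o_\phi^{n-j},\quad
\cJ(\phi)=\int_X\phi\,\o^n-E(\phi),\quad
\Ent(\phi)=\int_XF_\phi\,\o_\phi^n .
\]
Recall that $\Ent\ge0$, $0\le\cJ\le\cI$, $\sup_X\phi\le\int_X\phi\,\o^n+C$, and
\[
E(\phi)-\int_X\phi\,\o_\phi^n=(\cI-\cJ)(\phi)\ge\frac{\cI(\phi)}{n+1}.
\]
We need two results from pluripotential theory.

\begin{theorem}[\cite{Ti}; \cite{Ko,DDG}]\label{tools}
\textup{(i)} There are $a,C>0$ such that $\int_Xe^{-2a\psi}\o^n\le C$ for all $\o$-psh functions $\psi$ with $\sup_X\psi=0$.

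\textup{(ii)} Let $q>1$ and let $f\in L^q$ be a probability density. Then $\o_\psi^n=f\o^n$ has a unique bounded $\o$-psh solution with $\sup_X\psi=0$. For $\alpha<2/(1+\frac{nq}{q-1})$, the norm $\|\psi\|_{C^\alpha}$ is bounded in terms of $q$, $\alpha$ and an upper bound for $\|f\|_{L^q}$.
\end{theorem}

We also recall some facts about geodesics \cite{Ch}. Let $\Sigma=\{z\in\mathbb C:\ 0\le s:=z+\bar z\le1\}/i\mathbb Z$, and put $\tilde\o=\o+i\,dz\wedge d\bar z$ on $X\times\Sigma$. The geodesic from $u\in\cH$ to $v\in\cH$ is the largest $\o$-psh function $U$ on $X\times\Sigma$ equal to $u$ at $s=0$ and to $v$ at $s=1$. It is of class $C^1$ up to the boundary, independent of $\operatorname{Im}z$, and convex in $s$. Its final velocity
\[
V(u,v):=\partial_sU|_{s=1}\in C^0(X)
\]
satisfies
\begin{equation}\label{vel}
v-u\le V\le\sup_X(v-u),\qquad\int_XV\o_v^n=E(v)-E(u),\qquad\int_XV^2\o_v^n=d_2(u,v)^2 .
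\end{equation}
For $b$ large, the function $U^0:=(1-s)u+sv-bs(1-s)$ satisfies
\begin{equation}\label{barrier}
\o+\ddb U^0\ge b^{-1}\tilde\o,\qquad0\le U-U^0\le bs(1-s).
\end{equation}
Here $b$ depends only on $\|u-v\|_{C^1}$ and on positive lower bounds for $\o_u$ and $\o_v$.

The constant $A>0$ will be fixed in Theorem \ref{key}. It is so large that
\[
\chi:=\Ric\o+A\o
\]
is a K\"ahler form. For $\phi\in\cH$ we set
\[
G=F_\phi-A\phi,\qquad w=e^{pG},\qquad\Phi(\phi)=\int_Xw\,\o_\phi^n,\qquad\cN=\frac1p\log\Phi+AE .
\]
Then $\cN(0)=0$, and $\cN$ does not change when a constant is added to $\phi$. We first check that a bound on $\cN$ gives compactness.

\begin{proposition}\label{comp}
Let $\phi\in\cH$ and $L:=1+\log\|f_\phi\|_{L^{1+p}}$. Then $\cN(\phi)\geq 0$ and
\begin{equation}\label{equiv}
\cN(\phi)\le CL,\qquad L+\osc_X\phi\le C(1+\cN(\phi)).
\end{equation}
Moreover, for every $\delta>0$ there is $C_\delta$ such that
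\begin{equation}\label{small}
\osc_X\phi\le\delta\,\cN(\phi)+C_\delta(1+\cI(\phi)).
\end{equation}
\end{proposition}

\begin{proof}
Normalize $\sup_X\phi=0$. We claim that for $\gamma>0$ and $M\geq 0$,
\begin{equation}\label{claim}
\int_Xe^{-\gamma\phi}\o^n\le e^M\quad\Longrightarrow\quad\osc_X\phi\le C(L+M)/\gamma+C .
\end{equation}
Put $q=1+p/2$. The set $\{\phi<-m\}$ has volume at most $e^{M-\gamma m}$. By H\"older's inequality, $\|2^nf_\phi\mathbf 1_{\{\phi<-m\}}\|_{L^q}\le\frac12$ for $m=C(L+M)/\gamma$. Choose a smooth $\vartheta$ with $\mathbf 1_{\{\phi\le-m-1\}}\le\vartheta\le\mathbf 1_{\{\phi<-m\}}$. By \cite{Y} there are $\psi\in\cH$ and a constant $c_0\in[\frac12,1]$ with
\[
\o_\psi^n=(2^n\vartheta f_\phi+c_0)\,\o^n,\qquad\sup_X\psi=0.
\]
Theorem \ref{tools}(ii) gives $\psi\ge-C$. At a minimum point of $\phi-\psi/2$ we have $\o_\phi\ge\o_\psi/2$, hence $f_\phi>\vartheta f_\phi$, hence $\phi>-m-1$. So $\phi-\psi/2\ge-m-1$ on $X$, and \eqref{claim} follows.

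With $\gamma=2a$, \eqref{claim} gives $\osc_X\phi\le CL$. Since $E(\phi)\le0$, it follows that $\cN\le CL$. Conversely, Jensen's inequality gives
\[
\cN\ge\int_XG\,\o_\phi^n+AE=\Ent+A(\cI-\cJ)\ge\frac{A\,\cI}{n+1}.
\]
As $\phi\le0$ and $-E\le\cI+C$, we get $\log\int_Xf_\phi^{1+p}\o^n\le p(\cN-AE)\le C(1+\cN)$. This proves \eqref{equiv}.

For \eqref{small}, let $\gamma\ge a$ and $m_0=\int_X(1-\phi)\o_\phi^n\le C+\cI$. Solve $\o_\psi^n=m_0^{-1}(1-\phi)\o_\phi^n$ with $\sup_X\psi=0$. At a maximum point of $a\psi-\gamma\phi$ we have $a\o_\psi\le\gamma\o_\phi$, so $1-\phi\le(\gamma/a)^nm_0$ there. Hence $a\psi-\gamma\phi\le\gamma(\gamma/a)^nm_0$ on $X$. By Theorem \ref{tools}(i), \eqref{claim} applies with $M=C_\gamma(1+\cI)$. Now take $\gamma$ large and use \eqref{equiv}.
\end{proof}

Next we prove that $\cN$ lies above its tangents along geodesics.

\begin{proposition}\label{convex}
For all $u,v\in\cH$ we have $\cN(v)-\cN(u)\le d\cN_v(V(u,v))$.
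\end{proposition}

\begin{proof}
Adding a constant to $u$ changes neither side, so we may assume $\Phi(u)=\Phi(v)$. By \eqref{vel}, it is then enough to show that $d\Phi_v(V)\ge0$.

We use a variant of Chen's $\varepsilon$-geodesics. For small $\varepsilon>0$ consider the Dirichlet problem on $X\times\Sigma$, with boundary values $u$ and $v$,
\[
\Omega^{n+1}=(n+1)\,\varepsilon\,e^{AU^\varepsilon}\o^n\wedge i\,dz\wedge d\bar z,\qquad\Omega:=\o+\ddb U^\varepsilon>0 .
\]
Since $U^0$ is a smooth subsolution, there is a solution that is smooth up to the boundary \cite[Theorem 1.1]{GL}. It is unique by the maximum principle, hence independent of $\operatorname{Im}z$. Clearly $U^\varepsilon\le U$. By \eqref{barrier} and the comparison principle, $U^\varepsilon\ge(1-\eta)U+\eta U^0$ with $\eta=O(\varepsilon^{1/(n+1)})$. Thus $0\le U-U^\varepsilon\le\eta bs(1-s)$, and $\partial_sU^\varepsilon|_{s=1}\to V$ uniformly.

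Put $\phi_s=U^\varepsilon(\cdot,s)$, and regard $G$ and $w$ as functions on $X\times\Sigma$. Let $\xi$ be the lift of $\partial_z$ that is $\Omega$-orthogonal to the fibres, and let $\kappa=\Omega(\xi,\bar\xi)$. The equation says precisely that $\kappa=\varepsilon e^{-G}$.

Let $\Psi$ be a local potential of $\Omega$, and let $\Theta=\ddb\log\det(\Psi_{j\bar k})$, where $j,k$ are fibre indices. We have $\kappa=\Psi_{z\bar z}-\Psi^{j\bar k}\Psi_{z\bar k}\Psi_{j\bar z}$. At a given point, make a linear change of coordinates so that $\Psi_{j\bar k}=\delta_{jk}$ and $\Psi_{z\bar k}=0$. With $\Delta$ the Laplacian of the fibre, we find there
\[
\Delta\kappa=\sum_l\Psi_{z\bar zl\bar l}-\sum_{k,l}\big(|\Psi_{zl\bar k}|^2+|\Psi_{z\bar k\bar l}|^2\big),\qquad
\Theta(\xi,\bar\xi)=\sum_l\Psi_{z\bar zl\bar l}-\sum_{k,l}|\Psi_{zl\bar k}|^2 .
\]
So $\Theta(\xi,\bar\xi)\ge\Delta\kappa$; compare \cite{Sch}. On the total space $\ddb G=\Theta+\chi-A\Omega$, and $\Delta\kappa=\kappa(|\nabla G|^2-\Delta G)$. Therefore
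\[
\frac{\ddb G\wedge\Omega^n}{\o_{\phi_s}^n\wedge i\,dz\wedge d\bar z}=\ddb G(\xi,\bar\xi)+\kappa\Delta G\ge\Delta\kappa-A\kappa+\kappa\Delta G\ge-A\kappa .
\]
Now $\frac{d^2}{ds^2}\Phi(\phi_s)\,i\,dz\wedge d\bar z$ is the fibre integral of $\ddb w\wedge\Omega^n$, and $\ddb w\ge pw\,\ddb G$. Hence
\[
\frac{d^2}{ds^2}\Phi(\phi_s)\ge-pA\int_Xw\kappa\,\o_{\phi_s}^n=-pA\varepsilon\int_Xf_{\phi_s}^p\,e^{(1-p)A\phi_s}\o^n\ge-C(u,v)\,\varepsilon .
\]
In the last step we used $U^\varepsilon\le U$ and $\int_Xf_{\phi_s}^p\o^n\le1$. Since $\Phi(u)=\Phi(v)$, it follows that $d\Phi_v(\partial_sU^\varepsilon|_{s=1})\ge-C(u,v)\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

We come to the main computation. Fix $\phi\in\cH$. Traces, norms, covariant derivatives and $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ refer to $\o_\phi$, and $|\nabla G|^2=g^{j\bar k}G_jG_{\bar k}$. Put
\[
R=\Ric\o_\phi+A\o_\phi,\qquad r=\tr R=S_\phi+nA,\qquad h=\tr\chi,\qquad D=\Delta G .
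\]
Then $R$ is closed, and
\begin{equation}\label{basic}
\ddb G=\chi-R,\qquad D=h-r,\qquad\Delta w=pw\,(D+p|\nabla G|^2).
\end{equation}
For a real $(1,1)$-form $\eta$ we write $\eta[G]=\langle\eta,i\partial G\wedge\bar\partial G\rangle$. We denote by $\mu(\cdot)$ the integral against the probability measure $w\,\o_\phi^n/\Phi$, and we set
\[
\cD(\phi):=\mu(|R|^2+h^2).
\]
Under a variation $\psi$ of $\phi$, the measure $\o_\phi^n$ varies by $\Delta\psi\,\o_\phi^n$ and $G$ varies by $\Delta\psi-A\psi$. Hence
\begin{equation}\label{dN}
d\cN_\phi(\psi)=(1+p)\,\mu\big(\psi(D+p|\nabla G|^2)\big)-A\mu(\psi)+A\int_X\psi\,\o_\phi^n .
\end{equation}
Integrating $\Delta w$ gives
\begin{equation}\label{grad}
p\,\mu(|\nabla G|^2)=-\mu(D)\le C\cD^{1/2}.
\end{equation}
In particular
\begin{equation}\label{lip}
|d\cN_\phi(\psi)|\le C\|\psi\|_{L^\infty}(1+\cD)^{1/2}.
\end{equation}

\begin{theorem}\label{key}
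There are $A,a_0,C>0$, depending only on $(X,\o,p)$, such that for all $\phi\in\cH$
\[
d\cN_\phi(S_\phi-\bar S)\le C-a_0\cD(\phi).
\]
\end{theorem}

\begin{proof}
Put $c=p/(1-p)$, so that $nc<1$. By \eqref{dN} and \eqref{grad},
\begin{equation}\label{T}
d\cN_\phi(S_\phi-\bar S)=-(1+p)T-A\mu(S_\phi-\bar S),\qquad T:=-\mu\big(r(D+p|\nabla G|^2)\big).
\end{equation}
We need a lower bound for $T$.

\emph{Step 1: an identity.} If $\eta$ is a closed real $(1,1)$-form, then $\int_X\eta\wedge\ddb w\wedge\o_\phi^{n-2}=0$. This means that
\[
\mu\big(\langle\eta,\ddb G\rangle+p\,\eta[G]\big)=\mu\big(\tr\eta\,(D+p|\nabla G|^2)\big).
\]
Taking $\eta=R$ and $\eta=\chi$ and using \eqref{basic}, we get
\begin{align}
T&=\mu\big(|R|^2-\langle R,\chi\rangle-p\,R[G]\big),\label{i1}\\
p\,\mu(\chi[G])&=\mu\big(hD+p\,h|\nabla G|^2+\langle R,\chi\rangle-|\chi|^2\big).\label{i2}
\end{align}
Let $G_{jk}$ be the $(2,0)$ part of the covariant Hessian of $G$, and let $G^j=g^{j\bar k}G_{\bar k}$. The Bochner--Kodaira formula with the weight $w$ reads
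\[
\mu(|G_{jk}|^2)=\mu\big((D+p|\nabla G|^2)^2-(\Ric\o_\phi-p\,\ddb G)[G]\big).
\]
The divergence theorem for the vector field $w|\nabla G|^2G^j\partial_j$ gives
\[
\mu\big(D|\nabla G|^2+p|\nabla G|^4+\operatorname{Re}(G_{jk}G^jG^k)+(\ddb G)[G]\big)=0 .
\]
Put $B_{jk}=G_{jk}+pG_jG_k$ and expand $|B|^2$. By the last two formulas all the quartic terms cancel, and we obtain
\begin{equation}\label{i3}
\begin{split}
\mu(|B|^2)&=\mu\big(D^2-p\,(\ddb G)[G]-(\Ric\o_\phi)[G]\big)\\
&=\mu\big(D^2-p\,\chi[G]-(1-p)R[G]+A|\nabla G|^2\big).
\end{split}
\end{equation}
Use \eqref{i3} to eliminate $R[G]$ from \eqref{i1}, and then \eqref{i2} to eliminate $\chi[G]$. Since $hD-D^2=rh-r^2$, the result is
\begin{equation}\label{star}
T=\mu\Big(|R|^2-cr^2+c\,rh-c|\chi|^2-(1-c)\langle R,\chi\rangle+cp\,h|\nabla G|^2+c|B|^2-cA|\nabla G|^2\Big).
\end{equation}

\emph{Step 2: the term $\langle R,\chi\rangle$.} The metrics $\chi/A$ converge smoothly to $\o$ as $A\to\infty$. So for large $A$ the bisectional curvature of $\chi$ is at most $K/A$, with $K=K(X,\o)>0$. The Chern--Lu inequality gives
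\[
h\,\Delta\log h\ge\langle R,\chi\rangle-Ah-\tfrac KAh^2 .
\]
Let $\sigma>0$ and $y=\log h+\sigma G$. Then $\nabla\log(wh)=\nabla y+(p-\sigma)\nabla G$, so
\[
\mu(h\Delta y)=-\mu\big(h\,(|\nabla y|^2+(p-\sigma)\operatorname{Re}\langle\nabla G,\nabla y\rangle)\big)\le\frac{(\sigma-p)^2}4\,\mu(h|\nabla G|^2).
\]
As $\Delta\log h=\Delta y-\sigma(h-r)$, we conclude that
\begin{equation}\label{CL}
\mu(\langle R,\chi\rangle)\le\mu\Big(\frac{(\sigma-p)^2}4h|\nabla G|^2-\sigma h^2+\sigma rh+Ah+\frac KAh^2\Big).
\end{equation}

\emph{Step 3: the choice of constants.} Let $\beta>0$ and take $\sigma=(c+\beta)/(1-c)$. Insert \eqref{CL} in \eqref{star}, and use $|\chi|^2\le h^2$ and $r^2\le n|R|^2$. This gives
\[
T\ge\mu\Big((1-nc)|R|^2-\beta rh+\big(\beta-\tfrac KA\big)h^2+\lambda_\beta\,h|\nabla G|^2-cA|\nabla G|^2-Ah\Big),
\]
where $\lambda_\beta=cp-\frac14(1-c)(\sigma-p)^2$. At $\beta=0$ we have $\sigma=p/(1-2p)$ and
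\[
\lambda_0=\frac{p^2}{1-p}\Big(1-\frac{p^2}{1-2p}\Big),
\]
which is positive because $p<\frac13$. Fix $\beta>0$ so small that $\lambda_\beta\ge0$ and $n\beta\le1-nc$. Then fix $A$ so large that $K/A\le\beta/4$. Since $\beta|rh|\le\frac{n\beta}2|R|^2+\frac\beta2h^2$, \eqref{grad} yields
\[
T\ge\frac{1-nc}2\,\mu(|R|^2)+\frac\beta4\,\mu(h^2)-C\cD^{1/2}.
\]
The other term in \eqref{T} is at most $C(1+\cD^{1/2})$. The theorem follows.
\end{proof}

The next statement is all that the applications need. It is a property of individual metrics, with no reference to a flow.

\begin{theorem}\label{static}
There is $C_0=C_0(X,\o,p)$ such that for every $\phi\in\cH$ and every continuous $\zeta$ with $|\zeta|\le1$:
\begin{itemize}
\item[(i)] $d\cN_\phi(S_\phi-\bar S+\zeta)\le C_0$;
\item[(ii)] $d\cN_\phi(S_\phi-\bar S+\zeta)\le-1$ if $\cN(\phi)\ge C_0(1+\cI(\phi))$.
\end{itemize}
\end{theorem}

\begin{proof}
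By Theorem \ref{key} and \eqref{lip}, $d\cN_\phi(S_\phi-\bar S+\zeta)\le C-\frac{a_0}2\cD$. This gives (i), and reduces (ii) to showing that $\cD$ is large.

Normalize $\sup_X\phi=0$. Then $|V(0,\phi)|\le\osc_X\phi$ by \eqref{vel}. Proposition \ref{convex}, \eqref{lip} and \eqref{small} give
\[
\cN(\phi)\le d\cN_\phi(V(0,\phi))\le C\big(\delta\,\cN(\phi)+C_\delta(1+\cI(\phi))\big)(1+\cD)^{1/2},
\]
with $C$ independent of $\delta$. If $\cN(\phi)\ge\delta^{-1}C_\delta(1+\cI(\phi))$, it follows that $(1+\cD)^{1/2}\ge(2C\delta)^{-1}$. It remains to fix $\delta$ small enough.
\end{proof}

\begin{rmk}
Suppose that $2\pi c_1(X)=\lambda[\o]$ with $\lambda\ge0$. Then there is an exact monotonicity formula. Take a volume form $\nu$ with Ricci form $\lambda\o$, and put $G=\log(\o_\phi^n/\nu)+\lambda\phi$. Step 1 applies with $A=-\lambda$ and $\chi=0$. Along the Calabi flow it gives
\[
\frac d{dt}\,\frac1p\log\int_Xe^{pG}\o_\phi^n=-(1+p)\,\mu\big(|R|^2-cr^2+c|B|^2\big)-\frac{2p^2\lambda}{1-p}\,\mu(|\nabla G|^2).
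\]
The right-hand side is nonpositive for $0<p\le\frac1{n+1}$. We do not know the best exponent $p$ in Theorem \ref{main}.
\end{rmk}

\section{Applications to the Calabi flow}

Along a smooth Calabi flow, Theorem \ref{static} with $\zeta=0$ gives
\[
\cN(\phi_t)\le\cN(\phi_0)+C_0t,\qquad\cN(\phi_t)\le\max\Big\{\cN(\phi_0),\ C_0\big(1+\sup_{s\le t}\cI(\phi_s)\big)\Big\}.
\]
Together with \eqref{equiv}, this proves \eqref{mainest} for as long as the flow is smooth.

\begin{proof}[Proof of Corollary \ref{sing}]
By \eqref{mainest}, $f_{\phi_t}$ is bounded in $L^{1+p}$ on $[0,T)$ for every $p<\frac1{n+1}$. The energy $E(\phi_t)$ is constant and lies between $\inf_X\phi_t$ and $\sup_X\phi_t$. So Theorem \ref{tools}(ii) bounds $\phi_t$ in $C^\alpha$ for every $\alpha<2/(n+1)^2$. The Calabi energy decreases along the flow, hence the path has finite $d_2$-length and converges in $L^1$ as $t\to T$. The Arzel\`a--Ascoli theorem now gives (i).

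For K\"ahler metrics in a fixed class, the diameter, volume and Sobolev estimates in (ii) hold with constants that depend only on an $L^q$ bound for the volume ratio, for any $q>1$. This is proved in \cite{GT}, building on \cite{GPSS}; see also \cite{Vu}. Precompactness follows from the diameter and volume bounds by Gromov's criterion.
\end{proof}

\section{Applications to the weak Calabi flow}

We recall the construction of the weak flow. The space $(\cE^2,d_2)$ is a complete CAT(0) space, and $\cI\le Cd_2(0,\cdot)$ \cite{Da,CDH}. The K-energy satisfies $d\cK_v(\psi)=-\int_X\psi(S_v-\bar S)\o_v^n$. It extends to a convex lower semicontinuous function on $\cE^2$, and every $z\in\cE^2$ is a limit of potentials $z_j\in\cH$ with $\cK(z_j)\to\cK(z)$ \cite{BDL1}.

For $\tau>0$ let $P_\tau u$ be the unique minimizer of $\cK+\frac1{2\tau}d_2(u,\cdot)^2$. The map $P_\tau$ does not increase distances, and the weak flow is $\phi_t=\lim_{m\to\infty}P_{t/m}^m\phi_0$ \cite{Ma,St,BDL1}. If $\cK(\phi_0)<\infty$, then by \cite[Theorem 4.0.4]{AGS}
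\begin{equation}\label{scheme}
\max_{0\le k\le m}d_2\big(P_{t/m}^k\phi_0,\ \phi_{kt/m}\big)\longrightarrow0\qquad\text{as }m\to\infty .
\end{equation}

Formally, $v=P_\tau u$ solves $\tau(S_v-\bar S)=V(u,v)$. We will solve this equation in $\cH$ up to a small uniform error, using two further known results.

First, define $\cJ_\chi$ by $\cJ_\chi(0)=0$ and $d\cJ_\chi(\psi)=\int_X\psi(\tr_{\o_v}\chi-\bar\chi)\o_v^n$, where $\bar\chi=\bar S+nA$. Then
\[
\cK+\cJ_\chi=\Ent+A(\cI-\cJ),\qquad|\cJ_\chi|\le C(1+\cI).
\]
For $\sigma\in[0,1]$ put $\cK_\sigma=\cK+(1-\sigma)\cJ_\chi$. By Berman--Berndtsson \cite{BB},
\begin{equation}\label{BB}
\cK_\sigma(v)-\cK_\sigma(u)\le d(\cK_\sigma)_v(V(u,v)),\qquad u,v\in\cH .
\end{equation}

\begin{theorem}[Chen--Cheng \cite{CC}]\label{CC}
Let $v\in\cH$ with $\sup_Xv=0$ satisfy $\Delta_{\o_v}F_v=-k+\tr_{\o_v}\eta$, where $k$ is a smooth function and $\eta$ ranges over a bounded set of smooth closed real $(1,1)$-forms. Then for every $q<\infty$, the norms $\|v\|_{W^{4,q}}$ and $\|F_v\|_{W^{2,q}}$ are bounded in terms of $q$ and upper bounds for $\Ent(v)$ and $\|k\|_{L^\infty}$.
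\end{theorem}

The homotopy in the next proof is the one used in \cite{Zh}; see also \cite{Hi}.

\begin{proposition}\label{prox}
For every $u\in\cH$, $\tau>0$ and $\varepsilon\in(0,1]$ there is $v\in\cH$ such that
\begin{equation}\label{approx}
\|\tau(S_v-\bar S)-V(u,v)\|_{L^\infty}\le\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
In this proof constants may also depend on $u$, $\tau$ and $\varepsilon$.

\emph{Step 1: smoothing the velocity.} Let $v,v'\in\cH$ have $C^2$ norms at most $\Lambda$, with $\o_v,\o_{v'}\ge\o/\Lambda$. We claim that
\begin{equation}\label{Vlip}
\|V(u,v)-V(u,v')\|_{L^\infty}\le C_\Lambda\|v-v'\|_{C^2}.
\end{equation}
By \eqref{vel} we may assume that $\psi=v'-v$ is small in $C^2$. Let $U,U'$ be the geodesics from $u$ to $v,v'$. By \eqref{barrier}, the function $(1-\eta)U+\eta U^0+s\psi$ is $\o$-psh for $\eta=C_\Lambda\|\psi\|_{C^2}\le1$. It has the boundary values of $U'$, so $U'\ge U-\eta bs(1-s)+s\psi$. Hence $V(u,v')\le V(u,v)+\eta b+\psi$, and \eqref{Vlip} follows by symmetry.

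Thus $V(u,\cdot)$ extends continuously, with values in $C^0(X)$, to all $v\in C^2$ with $\o_v>0$. For such $v\in C^3$, let $\Lambda(v)$ be the least $\Lambda\ge1$ with $\|v\|_{C^3}\le\Lambda$ and $\o_v\ge\o/\Lambda$. The image of $\{\Lambda(v)\le\Lambda\}$ under $V(u,\cdot)$ is precompact in $C^0$. So there is a continuous positive function $\delta(\Lambda)$ such that the heat semigroup of $\o$ satisfies
\[
\big\|e^{\delta(\Lambda(v))\Delta_\o}V(u,v)-V(u,v)\big\|_{L^\infty}\le\varepsilon/2 .
\]
Let $W(v)$ be $e^{\delta(\Lambda(v))\Delta_\o}V(u,v)$ minus its average with respect to $\o_v^n$. It depends continuously on $v\in C^3$, and it is bounded in every $C^k$ when $\Lambda(v)$ is bounded. If $E(v)=E(u)$, then \eqref{vel} gives $\|W(v)-V(u,v)\|_{L^\infty}\le\varepsilon$.

\emph{Step 2: a fixed point problem.} Fix $\alpha\in(0,1)$. For $H\in C^{2,\alpha}(X)$, the Aubin--Yau equation $\o_{\tilde v}^n=e^{H+A\tilde v}\o^n$ has a unique solution $\tilde v\in C^{4,\alpha}$. It depends continuously on $H$. On bounded sets of $H$, both $\|\tilde v\|_{C^{4,\alpha}}$ and $\Lambda(\tilde v)$ are bounded. Add a constant to $\tilde v$ to obtain $v$ with $E(v)=E(u)$, and define $\cT H$ by
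\[
\Delta_{\o_v}\cT H=\tr_{\o_v}\chi-\bar\chi-W(v)/\tau,\qquad\int_X\cT H\,\o^n=0 .
\]
By Schauder theory, $\cT$ is a continuous compact map of $C^{2,\alpha}(X)$ to itself.

Suppose that $H=\sigma\cT H$ with $\sigma\in[0,1]$. Then $v$ is smooth by elliptic regularity. Since $H-(F_v-Av)$ is constant, \eqref{basic} gives
\begin{equation}\label{path}
S_v-\bar S=(1-\sigma)(\tr_{\o_v}\chi-\bar\chi)+\sigma W(v)/\tau .
\end{equation}
For $\sigma=1$ this implies \eqref{approx}. By Schaefer's fixed point theorem, it suffices to bound all such $H$ in $C^{2,\alpha}$, uniformly in $\sigma$.

\emph{Step 3: a priori estimates.} Write $V=V(u,v)$, $W=W(v)$ and $d=d_2(u,v)$. By \eqref{BB}, \eqref{path} and \eqref{vel},
\[
\cK_\sigma(v)\le\cK_\sigma(u)-\frac\sigma\tau\int_XVW\o_v^n\le C-\frac\sigma\tau(d^2-\varepsilon d).
\]
Since $|\cJ_\chi(v)|\le C(1+d)$, we obtain
\[
\Ent(v)+A(\cI-\cJ)(v)=\cK_\sigma(v)+\sigma\cJ_\chi(v)\le C .
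\]
So $\Ent(v)$ and $\cI(v)$ are bounded. As $E(v)=E(u)$, so is $|\sup_Xv|$. Then \eqref{vel} gives $W\le C$, and \eqref{path} gives $\Delta_{\o_v}F_v\ge-C-C_1\tr_{\o_v}\o$.

This one-sided bound is enough for a $C^0$ estimate, by an argument of the type used in \cite{CC}. Put $\hat v=v-\sup_Xv$ and $\rho=\sqrt{1+F_v^2}-\hat v$. The bounds on $\Ent(v)$ and $\cI(v)$ give $m:=\int_X\rho\,\o_v^n\le C$. Solve $\o_\psi^n=m^{-1}\rho\,\o_v^n$ with $\sup_X\psi=0$. By the arithmetic--geometric mean inequality,
\[
\Delta_{\o_v}\big(F_v+a\psi-(C_1+a)\hat v\big)\ge a\tr_{\o_v}\o_\psi-C\ge an(\rho/m)^{1/n}-C .
\]
At a maximum point of the function in brackets we get $\rho\le C$, which bounds both $F_v$ and $-\hat v$ at that point. Hence $F_v\le C-a\psi$ on $X$. By Theorem \ref{tools}, $f_v$ is bounded in $L^2$, and so $v$ is bounded.

By \eqref{vel}, $W$ is now bounded on both sides. Theorem \ref{CC} applies to \eqref{path} with $\eta=\Ric\o-(1-\sigma)\chi$, and it bounds $\Lambda(v)$. Then $W$ is bounded in every $C^k$, and Schauder estimates bound $H=\sigma\cT H$ in $C^{2,\alpha}$.
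\end{proof}

\begin{lemma}\label{close}
If $u,v\in\cH$ satisfy \eqref{approx}, then $d_2(v,P_\tau u)\le2\varepsilon$.
\end{lemma}

\begin{proof}
Let $z\in\cH$, and let $u_s$ and $z_s$ be the geodesics from $u$ and from $z$ to $v$. Write $V=V(u,v)$ and $Y=V(z,v)$. We claim that
\begin{equation}\label{cos}
d_2(u,z)^2\ge\int_X(V-Y)^2\o_v^n=d_2(u,v)^2-2\int_XVY\o_v^n+d_2(v,z)^2 .
\end{equation}
Let $y_s$ be the largest $\o$-psh function below $\min(u_s,z_s)$. We use the CAT(0) inequality, then the Pythagorean formula of \cite{Da}, and then the lower bound in \cite{Da} for the distance between ordered potentials:
\[
\begin{split}
(1-s)^2d_2(u,z)^2&\ge d_2(u_s,z_s)^2=d_2(u_s,y_s)^2+d_2(z_s,y_s)^2\\
&\ge\int_X(u_s-z_s)_+^2\,\o_{u_s}^n+\int_X(z_s-u_s)_+^2\,\o_{z_s}^n .
\end{split}
\]
As $s\to1$, the quotient $(z_s-u_s)/(1-s)$ tends uniformly to $V-Y$, and both measures tend weakly to $\o_v^n$. This proves \eqref{cos}.

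By \eqref{BB} with $\sigma=1$ and by \eqref{approx},
\[
\cK(z)\ge\cK(v)+\frac1\tau\int_XVY\o_v^n-\frac\varepsilon\tau\,d_2(v,z).
\]
Combining this with \eqref{cos}, we get
\[
\cK(z)+\frac{d_2(u,z)^2}{2\tau}\ge\cK(v)+\frac{d_2(u,v)^2}{2\tau}+\frac{d_2(v,z)\,\big(d_2(v,z)-2\varepsilon\big)}{2\tau}.
\]
By approximation this holds for all $z\in\cE^2$. For the minimizer $z=P_\tau u$ the last term must be nonpositive.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t>0$ and put $L_0=1+\log\|f_0\|_{L^{1+p}}$. Approximate $f_0$ in $L^{1+p}$ by smooth positive probability densities. By \cite{Y} and Theorem \ref{tools}(ii), the corresponding potentials $v_0^m\in\cH$, suitably normalized, converge uniformly to $\phi_0$. By \eqref{equiv}, $\cN(v_0^m)\le CL_0$ for large $m$.

Let $\tau=t/m$ and $\varepsilon=1/m^2$, with $m$ so large that $\varepsilon\le\tau$. Use Proposition \ref{prox} repeatedly to construct $v_1^m,\dots,v_m^m\in\cH$, each pair $(v_{k-1}^m,v_k^m)$ satisfying \eqref{approx}. By Lemma \ref{close}, and since $P_\tau$ does not increase distances,
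\[
d_2(v_k^m,P_\tau^k\phi_0)\le d_2(v_0^m,\phi_0)+2/m,\qquad0\le k\le m .
\]
The potential $\phi_0$ has finite entropy, so \eqref{scheme} applies and $\max_kd_2(v_k^m,\phi_{k\tau})\to0$. The functional $\cI$ is $d_2$-continuous and $\{\phi_s\}_{s\le t}$ is compact. Hence for large $m$
\[
\max_k\cI(v_k^m)\le\cI_t+1,\qquad\text{where }\cI_t:=\sup_{s\le t}\cI(\phi_s).
\]

We drop the index $m$. By \eqref{approx}, $V(v_{k-1},v_k)=\tau(S_{v_k}-\bar S+\zeta_k)$ with $|\zeta_k|\le1$. Proposition \ref{convex} gives
\[
\cN(v_k)-\cN(v_{k-1})\le\tau\,d\cN_{v_k}(S_{v_k}-\bar S+\zeta_k).
\]
By Theorem \ref{static}, the right-hand side is at most $C_0\tau$, and it is negative when $\cN(v_k)\ge C_0(2+\cI_t)$. By induction on $k$,
\[
\cN(v_m)\le\cN(v_0)+C_0t,\qquad\cN(v_m)\le\max\{\cN(v_0),\ C_0(2+\cI_t)\}.
\]
Then \eqref{equiv} yields
\[
\log\|f_{v_m^m}\|_{L^{1+p}}+\osc_Xv_m^m\le C\big(L_0+\min\{t,\cI_t\}\big).
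\]

By Theorem \ref{tools}(ii) the potentials $v_m^m$ are equicontinuous. They converge to $\phi_t$ in $d_2$, hence in $L^1$, hence uniformly. Their Monge--Amp\`ere measures therefore converge weakly to $\o_{\phi_t}^n$, and the last bound passes to the limit. This proves \eqref{mainest}.

Finally, $t\mapsto\phi_t$ is continuous in $L^1$. By Theorem \ref{tools}(ii) with $q=1+p$, it is locally bounded in $C^\alpha$ for every $\alpha<\frac{2p}{n+(n+1)p}$. So it is continuous in each of these spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conv}]
A cscK potential is a fixed point of the weak flow, and the flow does not increase distances. So $d_2(0,\phi_t)$ is bounded, and hence so is $\cI(\phi_t)$. By \eqref{mainest} and Theorem \ref{tools}(ii), the family $\{\phi_t\}_{t\ge0}$ is precompact in $C^\alpha$. By \cite{BDL1} it converges in $L^1$ to a minimizer of $\cK$, and by \cite{BDL2} this minimizer is a smooth cscK potential. The convergence therefore holds in $C^\alpha$.
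\end{proof}

\end{document}
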